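\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ind}{ind}
\newcommand{\XX}{\mathfrak{X}}
\newcommand{\YY}{\mathfrak{Y}}
\newcommand{\ZZ}{\mathfrak{Z}}
\newcommand{\UU}{\mathfrak{U}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\kernel}{\mathcal{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
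\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\toto}{\rightrightarrows}

\begin{document}

\title{Non Abelian Gerbes and the Resolution Property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct smooth algebraic stacks with affine diagonal which are not quotient stacks and do not have the resolution property. This answers a question of Totaro in the negative, over every field. The examples are degenerations of non-abelian gerbes, and the obstruction is a function on the band. In characteristic zero they can be chosen with trivial generic stabilizer and a projective good moduli space. We also obtain a smooth stack which is not even Zariski locally a quotient stack, and one whose vector bundles all come from its moduli space. Finally, we prove a positive result for abelian stabilizers.
\end{abstract}

\tableofcontents

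\section{Introduction}

The study of the resolution property of algebraic stacks goes back to Thomason \cite{Thomason}. A stack has this property if each of its coherent sheaves is a quotient of a vector bundle. Totaro \cite{Totaro} and Gross \cite{Gross} showed that, for stacks with affine stabilizers, it amounts to being the quotient of a quasi-affine scheme by $\GL_N$. In particular, it forces the diagonal to be affine. Many positive results are known in the smooth case. Edidin-Hassett-Kresch-Vistoli \cite{EHKV} proved that smooth Deligne-Mumford stacks with trivial generic stabilizer are quotient stacks. Kresch-Vistoli \cite{KV} did the same, in characteristic zero, for smooth separated Deligne-Mumford stacks with quasi-projective coarse space. Alper-Hall-Rydh \cite{AHR} proved that a stack with affine diagonal and a good moduli space is a quotient stack \'etale locally on that space.

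An affine diagonal is not sufficient in general. The standard counterexamples are a $\Gm$-gerbe of infinite order over a normal surface \cite{EHKV} and the classifying stack of a non-isotrivial torus over a nodal curve. Both are abelian gerbes, and both depend on the singularities of the base. Totaro \cite{Totaro} asked the remaining question:
\begin{quote}
\emph{Does every smooth algebraic stack of finite type over a field, with affine diagonal, have the resolution property?}
\end{quote}
The closest negative result we know is due to Kresch \cite{Kresch}: the smooth stack of prestable curves of genus zero with at most two nodes is not a quotient stack. Its diagonal is not affine, because families of such curves admit flops. On the differentiable side, Pardon \cite{Pardon} proved that compact orbifolds are quotient stacks (see also \cite{BL}), while proper Lie groupoids without faithful representations are discussed in \cite{Trentinaglia, JM}.

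We show here that the answer to Totaro's question is no. We phrase our examples using the description of non-abelian gerbes by Laurent-Gengoux, Sti\'enon and Xu \cite{LSX}. There a gerbe is a groupoid extension, its kernel is a bundle of groups, and the fibers of the kernel are carried into one another by group isomorphisms, with an ambiguity recorded by the band. In this language, we carry a numerical invariant of vector bundles, the index, from one end of a gerbe to another. We then close up the ends so that they impose incompatible conditions. The table below summarizes the mechanism for the group $H=\SL_2\times\cdots\times\SL_2$.
\begin{center}
\begin{tabular}{|c|c|}
\hline \textsc{Geometry} & \textsc{Indices} \\
\hline vector bundle on an $H$-gerbe & locally constant function $q$ on the band \\
degeneration along a divisor & inequality $q_i\ge q_j$ \\
faithfulness along that divisor & strict inequality $q_i>q_j$ \\
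failure of the resolution property & oriented cycle of inequalities \\
\hline
\end{tabular}
\end{center}

The simplest example is easy to describe. Let $\SL_2\times\Sp_4$ act on $V=\Hom(k^2,k^4)$. The stack $[V/\SL_2\times\Sp_4]$ maps to $\Aff^1$, and over $\Gm$ it is the trivial gerbe with group $\SL_2\times\SL_2$. Glue two copies of it into a stack over $\PP^1$, using the outer automorphism that exchanges the two factors. The result is smooth, has affine diagonal, and does not have the resolution property (Theorem \ref{thm:main}).

We now outline the paper.

Section 2 recalls groupoid extensions and their bands, and introduces the index of a vector bundle on a gerbe.

In Section 3, we attach a smooth stack to an oriented graph whose arrows are labelled by divisors. It is a gerbe away from these divisors. We compute the constraint that each divisor places on the index.

Section 4 contains the main results. The stack attached to a graph has the resolution property exactly when the graph has no oriented cycle. Besides the example above, we obtain a smooth stack with a point no Zariski neighborhood of which is a quotient stack. Thus the \'etale topology cannot be replaced by the Zariski topology in \cite{AHR}, even for smooth stacks. We also obtain an example with trivial generic stabilizer and projective good moduli space, so that neither of the theorems of \cite{EHKV, KV} quoted above extends to reductive stabilizers. A last example has no vector bundles except those pulled back from its moduli space.

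In Section 5, we prove that an example with trivial generic stabilizer and projective good moduli space must have non-abelian stabilizers.

Two ingredients are classical. The index is Dynkin's, up to a factor, and the representation $V$ belongs to a well known series of prehomogeneous spaces \cite{SK}. Incompatible invariant metrics were used by Bergman to show that certain compact groups cannot be amalgamated (see \cite{JKTY} for an account), and our obstruction is of the same nature. Our examples have stabilizers of positive dimension. They say nothing about Totaro's other question, on stacks with quasi-finite stabilizers, or about the surjectivity of the Brauer map.

\paragraph{Conventions}
Stacks are algebraic and of finite type over a field $k$. Except in Theorem \ref{thm:main}, $k$ is algebraically closed, and points are $k$-points. The characteristic is arbitrary unless specified. Good moduli spaces are understood in the sense of Alper \cite{Alper}, and are used only in characteristic zero.

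\section{Gerbes, bands and indices}

\subsection{Vector bundles and stabilizers}

We first record how the two properties at stake are tested. A \textbf{quotient stack} is a stack $[P/\GL_N]$, where $P$ is an algebraic space. The fiber $W_x$ of a vector bundle $W$ at a point $x$ is a representation of the stabilizer $G_x$.

\begin{lem}\label{lem:no}
Let $BG_x\to\XX$ be a closed immersion, and let $K\subset G_x$ be a non-trivial subgroup of the affine group $G_x$. Assume that $K$ acts trivially on $W_x$ for every vector bundle $W$ on $\XX$. Then $\XX$ is not a quotient stack and does not have the resolution property.
\end{lem}

\begin{proof}
On $[P/\GL_N]$, the standard representation defines a vector bundle on which all stabilizers act faithfully. This proves the first assertion. For the second, take a representation of $G_x$ on which $K$ acts non-trivially, and push it forward to a coherent sheaf on $\XX$. If this sheaf were a quotient of $W$, the representation would be a quotient of $W_x$.
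\end{proof}

\begin{lem}\label{lem:yes}
Let $S$ be a quasi-projective scheme. If there is an affine morphism $g:\XX\to S\times B\GL_N$, then $\XX$ is a quotient stack with the resolution property.
\end{lem}

\begin{proof}
The associated $\GL_N$-torsor over $\XX$ is affine over $S$, so $\XX$ is a quotient stack. Let $\mathcal F$ be coherent on $\XX$. The map $g^*g_*\mathcal F\to\mathcal F$ is onto. Hence $\mathcal F$ is a quotient of $g^*\mathcal F'$ for some coherent subsheaf $\mathcal F'\subset g_*\mathcal F$. For large $m$, the sheaf $\mathcal F'(m)$ on $S$ is generated by a finite dimensional $\GL_N$-stable space $R$ of sections. Then $g^*(\OO(-m)\otimes R)$ surjects onto $\mathcal F$.
\end{proof}

We shall apply this together with the following theorem of Matsushima and Richardson \cite{Richardson}: if $G\subset\GL_N$ is a reductive subgroup, then $\GL_N/G$ is affine. Equivalently, $BG\to B\GL_N$ is an affine morphism.

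\subsection{Groupoid extensions and their band}

We follow \cite[Sections 2 and 3]{LSX}, with schemes in place of manifolds. Fix a finite set $I$, and put $H=(\SL_2)^I$.

\begin{defn}
An \textbf{$H$-extension} $X_1\to Y_1\toto M$ is a smooth surjective morphism of smooth groupoids over a scheme $M$, equal to the identity on $M$, whose kernel $\kernel\to M$ is \'etale locally isomorphic to the group scheme $M\times H$.
\end{defn}

The stack presented by $X_1\toto M$ is then an $H$-gerbe over the stack presented by $Y_1\toto M$. Conjugation in $X_1$ induces an action of $Y_1$ on $\kernel$ by outer isomorphisms, and the band is the resulting $\Out(H)$-torsor over $Y_1\toto M$.

Here $\Out(H)$ is the permutation group of $I$. The band is therefore equivalent to the finite \'etale cover $\tilde M\to M$ whose fiber over $m$ is the set of simple factors of $\kernel_m$, together with the action of $Y_1$ on it. When $Y_1\toto M$ presents a scheme $N$, this cover descends to a cover $\tilde N\to N$, which we also call the \textbf{band}. The band of the trivial gerbe $N\times BH$ is $N\times I$.

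\subsection{The index of a vector bundle}

Let $R$ be a representation of $\SL_2$, with weight spaces $R_n$ for the diagonal torus. Set
\[ \ind(R)=\sum_{n\in\Z} n^2\dim R_n . \]
This integer is unchanged by automorphisms of $\SL_2$. It vanishes exactly when the torus acts trivially. Since the conjugates of the torus generate $\SL_2$, this happens exactly when $R$ is trivial.

A vector bundle $W$ on the gerbe is a representation of the groupoid $X_1\toto M$. We define its \textbf{index} to be the function
\[ q_W(m,L)=\ind(W_m|_L), \qquad (m,L)\in\tilde M . \]

\begin{prop}\label{prop:index}
Let $W$ be a vector bundle on an $H$-gerbe over a scheme $N$. Then $q_W$ descends to a locally constant function on the band $\tilde N$.
\end{prop}

\begin{proof}
\'Etale locally on $M$, we may assume that $\kernel=M\times H$. The diagonal torus of a simple factor then splits $W$ into weight subbundles, whose ranks are locally constant. Hence $q_W$ is locally constant on $\tilde M$. An arrow of $X_1$ gives an isomorphism between two fibers of $W$, and it intertwines the actions of the corresponding fibers of $\kernel$ through conjugation. Hence $q_W$ is invariant under the outer action of $Y_1$.
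\end{proof}

In particular, if $N$ is connected, a vector bundle $W$ on $N\times BH$ has well defined indices $q_l(W)\ge0$, for $l\in I$.

\begin{rmk}
Over $\mathbb C$, choose a connection on the extension in the sense of \cite[Section 4]{LSX}. Its parallel transport identifies the fibers of $\kernel$ as groups. Proposition \ref{prop:index} then says that the trace form of $W$ on the Lie algebra bundle of $\kernel$ is parallel, and that the holonomy acts on it through the band.
\end{rmk}

\section{Degenerations of gerbes}

In this section we extend the trivial $H$-gerbe across a divisor, in such a way that the total space remains smooth and the stabilizer jumps.

\subsection{Symplectic planes}

A \textbf{symplectic bundle} with values in a line bundle $\mathcal L$ is a vector bundle $F$ with a non-degenerate alternating form $\omega_F:\wedge^2F\to\mathcal L$. When $\mathcal L$ is not mentioned, it is $\OO$. Symplectic bundles of rank $2$ and $4$ are classified by $B\SL_2$ and $B\Sp_4$.

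\begin{lem}\label{lem:split}
Let $\sigma$ be a nowhere vanishing section of a line bundle $\mathcal L$ on a scheme. The following groupoids are naturally equivalent:
\begin{enumerate}
\item triples $(E,F,\varphi)$, where $E$ is symplectic of rank $2$, $F$ is symplectic of rank $4$ with values in $\mathcal L$, and $\varphi:E\to F$ satisfies $\varphi^*\omega_F=\sigma\,\omega_E$;
\item pairs $(E,E')$ of symplectic bundles of rank $2$.
\end{enumerate}
\end{lem}

\begin{proof}
Trivialize $\mathcal L$ by $\sigma$. Then $\varphi$ preserves the forms, so $F$ is the orthogonal direct sum of $\varphi(E)$ and $E'=\varphi(E)^\perp$. The inverse construction takes $F=E\oplus E'$, with $\varphi$ the first inclusion.
\end{proof}

Let $E_0=k^2$ carry its standard form, let $F_0=E_0\oplus E_0$ be the orthogonal sum, and put $V=\Hom(E_0,F_0)$. The formula
\[ \varphi^*\omega_{F_0}=f(\varphi)\,\omega_{E_0} \]
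defines a quadratic function $f:V\to\Aff^1$, which is invariant under $\SL_2\times\Sp_4$. It is flat and surjective. If $\iota\in V$ is the first inclusion, then $f(c\,\iota)=c^2$.

\subsection{The stack attached to a graph}

\begin{defn}
A \textbf{degeneration datum} consists of a smooth connected quasi-projective variety $S$, a finite oriented graph with vertex set $I$, and a smooth irreducible divisor $D_a\subset S$ for each arrow $a:s(a)\to t(a)$. We require that
\begin{enumerate}
\item $s(a)\ne t(a)$ for every arrow $a$;
\item the divisors $D_a$ are distinct, and their sum has simple normal crossings;
\item if $a\ne b$ and $D_a$ meets $D_b$, then $s(a)=s(b)$ and $t(a)\ne t(b)$.
\end{enumerate}
\end{defn}

Denote by $\sigma_a$ the canonical section of $\OO(D_a)$. For $p\in S$, let $J_p$ be the set of arrows $a$ with $p\in D_a$. A \textbf{star} is a subset $J$ of some $J_p$. The arrows of a star have a common source and distinct targets. Put
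\[ S_J=S\setminus\bigcup_{a\notin J}D_a, \qquad I_J=I\setminus t(J). \]
The open sets $S_J$ cover $S$, and $S_J\cap S_{J'}=S_{J\cap J'}$. The common source of the arrows of $J$ lies in $I_J$.

Let $\XX_J$ be the stack whose objects over a scheme $T\to S_J$ consist of
\begin{itemize}
\item a symplectic bundle $E_l$ of rank $2$, for each $l\in I_J$;
\item a symplectic bundle $F_a$ of rank $4$ with values in $\OO(D_a)|_T$, and a map $\varphi_a:E_{s(a)}\to F_a$ with $\varphi_a^*\omega_{F_a}=\sigma_a\,\omega_{E_{s(a)}}$, for each $a\in J$.
\end{itemize}
For $J'\subset J$, Lemma \ref{lem:split} gives an equivalence $\XX_J|_{S_{J'}}\simeq\XX_{J'}$. It replaces $(F_a,\varphi_a)$ by $E_{t(a)}=\varphi_a(E_{s(a)})^\perp$ for each $a\in J\setminus J'$. The replacements for different arrows do not interact, so these equivalences are compatible with composition. The $\XX_J$ therefore glue to a stack
\[ \pi:\XX\to S . \]
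Over $S^\circ=S\setminus\bigcup_aD_a$, it is the trivial gerbe $\XX^\circ=S^\circ\times BH$.

\begin{prop}\label{prop:local}
\begin{enumerate}
\item The stack $\XX$ is smooth and irreducible, and has affine diagonal.
\item Over each $p\in S$ there is a closed point $x_p$ with stabilizer
\[ G_p=(\SL_2)^{I_J}\times(\Sp_4)^J, \qquad J=J_p, \]
and $BG_p\to\XX$ is a closed immersion.
\item In characteristic zero, $\pi$ is a good moduli space, and the $x_p$ are the only closed points.
\end{enumerate}
\end{prop}

\begin{proof}
Choose an affine neighborhood $U\subset S_J$ of $p$ on which each $D_a$, $a\in J$, has an equation $f_a$. Since the crossings are normal, we may shrink $U$ so that $(f_a):U\to\Aff^J$ is smooth. Trivializing $\OO(D_a)$ by $\sigma_a/f_a$, we obtain
\begin{equation}\label{eq:chart}
\XX|_U=[Z/G_p], \qquad Z=\{(y,(\varphi_a))\in U\times V^J \mid f(\varphi_a)=f_a(y)\text{ for all }a\in J\}.
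\end{equation}

(1) The affine scheme $Z=U\times_{\Aff^J}V^J$ is smooth over $V^J$, hence smooth. It is faithfully flat over $U$, so the irreducible open substack $\XX^\circ$ is dense. By Eq.~\eqref{eq:chart}, the morphism $\XX\to\XX\times_S\XX$ is affine. As $S$ is separated, $\XX$ has affine diagonal.

(2) Take for $x_p$ the fixed point $(p,0)\in Z$.

(3) Over $U\cap S^\circ$ the stack is a gerbe. Hence an invariant function on $Z$ restricts there to the pullback of a function on $U\cap S^\circ$. By faithful flatness, that function is regular on $U$. Thus $\OO(Z)^{G_p}=\OO(U)$. Since $G_p$ is linearly reductive, $\pi$ is a good moduli space, and each of its fibers has a single closed point.
\end{proof}

\subsection{The index at a special point}

Let $\UU\subset\XX$ be a non-empty open substack. Then $\UU\cap\XX^\circ=N\times BH$, where $N\subset S^\circ$ is non-empty and open, hence connected. So a vector bundle $W$ on $\UU$ has indices $q_l(W)$, $l\in I$. For $l\in I_{J_p}$, we denote by $L_l\simeq\SL_2$ the $l$-th factor of $G_p$.

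The following formula is the source of all our examples.

\begin{prop}\label{prop:formula}
Let $W$ be a vector bundle on an open substack $\UU$ containing $x_p$.
\begin{enumerate}
\item If $J=J_p$ is non-empty, with common source $i$, then
\begin{equation}\label{eq:formula}
q_i(W)=\ind(W_{x_p}|_{L_i})+\sum_{a\in J}q_{t(a)}(W).
\end{equation}
\item If $q_l(W)=0$ for all $l\in I$, then $G_p$ acts trivially on $W_{x_p}$.
\end{enumerate}
\end{prop}

\begin{proof}
If $J$ is empty, (2) is the definition of the index. Assume that it is not, and embed $H$ in $G_p$ by
\[ (h_l)_{l\in I}\mapsto\big((h_l)_{l\in I_J},\,(h_i\oplus h_{t(a)})_{a\in J}\big). \]

\fbox{Step 1} We show that $q_l(W)$ is the index of $W_{x_p}$ for the $l$-th factor of this copy of $H$. In the chart \eqref{eq:chart}, put
\[ Q=\{(y,(c_a))\in U\times\Aff^J \mid c_a^2=f_a(y)\text{ for all }a\in J\}. \]
The map $(y,(c_a))\mapsto(y,(c_a\iota))$ sends $Q$ into the fixed locus of $H$ in $Z$. It therefore defines a morphism $Q\times BH\to\XX$, which takes $(p,0)$ to $x_p$.

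The scheme $Q$ is smooth over $\Aff^J$, so the locus where all $c_a$ are non-zero is dense in it. This locus maps to $\XX^\circ$. At its points, $\varphi_a(E_0)^\perp$ is the second summand of $F_0$. Hence the $l$-th factor of $H$ is mapped isomorphically onto the $l$-th factor of the stabilizer in $\XX^\circ$. Now apply Proposition \ref{prop:index} to the connected component of $(p,0)$ in the preimage of $\UU$.

\fbox{Step 2} Consider the weights of $W_{x_p}$ for the diagonal torus of $G_p$, counted with multiplicity. A weight has one coordinate $m_l$ for each $l\in I_J$. It has two coordinates $(n_a,n'_a)$ for each $a\in J$, corresponding to the two summands of $F_0$. By Step 1, with sums taken over all weights,
\[ q_i=\sum\Big(m_i+\sum_{a\in J}n_a\Big)^2, \qquad q_{t(a)}=\sum(n'_a)^2, \qquad q_l=\sum m_l^2 \quad (l\in I_J,\ l\neq i). \]
The weights are permuted by the Weyl group of $G_p$. This group contains the change of sign of any single coordinate, so the cross terms in $q_i$ cancel. It also contains the exchange of $n_a$ and $n'_a$, so $\sum n_a^2=\sum(n'_a)^2$. Eq.~\eqref{eq:formula} follows.

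If all the $q_l$ vanish, the same computation shows that all weights are zero. The conjugates of the torus generate $G_p$, which proves (2).
\end{proof}

\section{Smooth stacks without the resolution property}

\subsection{A criterion}

We first construct vector bundles on the stack $\XX$ attached to a degeneration datum.

\begin{lem}\label{lem:bundles}
Let $(n_l)_{l\in I}$ be non-negative integers such that
\begin{equation}\label{eq:n}
n_l\ge\sum_{s(a)=l}n_{t(a)} \qquad\text{for all } l\in I.
\end{equation}
Then $\bigoplus_lE_l^{\oplus n_l}$ extends from $\XX^\circ$ to a vector bundle $W$ on $\XX$. If all the inequalities are strict, the morphism $\XX\to S\times B\GL_N$ defined by $\pi$ and $W$ is affine.
\end{lem}

\begin{proof}
Choose disjoint sets $C_l$ of cardinality $n_l$. By Eq.~\eqref{eq:n}, we can choose pairwise disjoint subsets $C_a\subset C_{s(a)}$, together with bijections $C_a\simeq C_{t(a)}$. On $\XX_J$, set
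\[ W=\bigoplus_{a\in J}F_a^{\oplus C_a}\ \oplus\ \bigoplus_{l\in I_J}E_l^{\oplus(C_l\setminus\bigcup_{a\in J}C_a)} . \]
Away from $D_a$, Lemma \ref{lem:split} identifies $F_a^{\oplus C_a}$ with $E_{s(a)}^{\oplus C_a}\oplus E_{t(a)}^{\oplus C_{t(a)}}$. These identifications glue the bundles.

If the inequalities are strict, every $F_a$ and every $E_l$ occurs in this sum. In the chart \eqref{eq:chart}, $W$ is then associated with a closed embedding $G_p\to\GL_N$. Both maps $[Z/G_p]\to U\times BG_p\to U\times B\GL_N$ are affine.
\end{proof}

\begin{prop}\label{prop:cycle}
Assume that the arrow $a$ lies on an oriented cycle, and let $p\in S$ satisfy $J_p=\{a\}$. Then $L_{s(a)}\subset G_p$ acts trivially on $W_{x_p}$, for every vector bundle $W$ on $\XX$.
\end{prop}

\begin{proof}
Every divisor $D_b$ has a point lying on no other divisor. At such a point, Eq.~\eqref{eq:formula} gives $q_{s(b)}(W)\ge q_{t(b)}(W)$. Along a cycle, all these inequalities must be equalities. Eq.~\eqref{eq:formula} at $p$ then reads $\ind(W_{x_p}|_{L_{s(a)}})=0$.
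\end{proof}

\begin{thm}\label{thm:criterion}
Let $\XX$ be the stack attached to a degeneration datum. The following assertions are equivalent.
\begin{enumerate}
\item $\XX$ has the resolution property.
\item $\XX$ is a quotient stack.
\item The graph has no oriented cycle.
\end{enumerate}
\end{thm}

\begin{proof}
\fbox{1$\Rightarrow$3, 2$\Rightarrow$3} If there is a cycle, Proposition \ref{prop:cycle} and Lemma \ref{lem:no} rule out both (1) and (2).

\fbox{3$\Rightarrow$1, 3$\Rightarrow$2} If there is no cycle, the equations $n_l=1+\sum_{s(a)=l}n_{t(a)}$ can be solved recursively, starting from the vertices with no outgoing arrow. Apply Lemmas \ref{lem:bundles} and \ref{lem:yes}.
\end{proof}

\subsection{The example over the projective line}

Take $S=\PP^1$ and $I=\{1,2\}$, with two arrows
\[ a:1\to2,\quad D_a=\{0\}, \qquad\qquad b:2\to1,\quad D_b=\{\infty\}. \]
We denote the resulting stack by $\XX_{\PP^1}$. Its construction makes sense over any field. By Eq.~\eqref{eq:chart}, with $U=\Aff^1$ and $Z\simeq V$, it is the union of two open copies of $[V/\SL_2\times\Sp_4]$.

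We can now answer Totaro's question.

\begin{thm}\label{thm:main}
Over any field, $\XX_{\PP^1}$ is a smooth, geometrically irreducible stack of finite type with affine diagonal. It does not have the resolution property, and it is not a quotient stack. In characteristic zero, it has $\PP^1$ as a good moduli space.
\end{thm}

\begin{proof}
The geometric properties may be checked over an algebraic closure, where they follow from Proposition \ref{prop:local}. The arrows $a$ and $b$ form a cycle. By Proposition \ref{prop:cycle}, again applied over an algebraic closure, the factor $\SL_2$ of the stabilizer $\SL_2\times\Sp_4$ of the rational point $x_0$ acts trivially on the fiber of every vector bundle. The proof of Lemma \ref{lem:no} is valid over any field, and the result follows.
\end{proof}

The failure is already visible on the most natural complex that the stack carries.

\begin{cor}
The cotangent complex of $\XX_{\PP^1}$ is not quasi-isomorphic to a bounded complex of vector bundles. Its class in the Grothendieck group of perfect complexes is not a combination of classes of vector bundles.
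\end{cor}

\begin{proof}
Its restriction to $x_0$ has the virtual character $V^*-(\mathfrak{sl}_2\oplus\mathfrak{sp}_4)^*$. The roots of $\SL_2$ occur in it with multiplicity $-1$. By Proposition \ref{prop:cycle}, they do not occur in the fiber of any vector bundle.
\end{proof}

\subsection{A gerbe with non-trivial band}

The stack $\XX_{\PP^1}$ is Zariski locally a quotient stack. By twisting the band, we can concentrate the obstruction at a single point.

\begin{thm}\label{thm:local}
There is a smooth irreducible stack $\YY$ with affine diagonal, and a closed point $y\in\YY$, such that no open substack containing $y$ is a quotient stack or has the resolution property. In characteristic zero, $\YY$ has a smooth affine curve as a good moduli space.
\end{thm}

\begin{proof}
The involution $z\mapsto1/z$ acts freely on $S'=\PP^1\setminus\{1,-1\}$. Its quotient is a smooth affine curve $C$, and $S'\to C$ is an \'etale double cover. Together with the exchanges $1\leftrightarrow2$ and $a\leftrightarrow b$, the involution is an automorphism of order two of the degeneration datum. The construction of Section 3 is natural, so $\Z/2$ acts on $\XX'=\XX_{\PP^1}|_{S'}$. Put
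\[ \YY=[\XX'/(\Z/2)] . \]
Then $\YY\times_CS'=\XX'$. The geometric assertions follow from Proposition \ref{prop:local} by \'etale descent. Let $y$ be the image of $x_0$. Its stabilizer is that of $x_0$, and its residual gerbe is closed.

Let $N=S'\setminus\{0,\infty\}$. Over the image of $N$ in $C$, the stack $\YY$ is the gerbe presented by the $H$-extension of action groupoids
\[ (H\rtimes\Z/2)\times N\ \longrightarrow\ \Z/2\times N\ \toto\ N, \]
where $\Z/2$ exchanges the two factors of $H$. Its band is the double cover $N\to N/(\Z/2)$, which is irreducible.

Now let $W$ be a vector bundle on an open substack containing $y$. The band remains connected over any non-empty open subset of the base. By Proposition \ref{prop:index}, the index of $W$ is therefore constant. The pullback $W'$ of $W$ is defined on an open substack of $\XX'$ containing $x_0$, and it satisfies $q_1(W')=q_2(W')$. By Eq.~\eqref{eq:formula}, the subgroup $L_1$ acts trivially on $W'_{x_0}=W_y$. Lemma \ref{lem:no} concludes the proof.
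\end{proof}

\subsection{Trivial generic stabilizer}

The examples so far are generically gerbes. This feature can be removed.

\begin{thm}\label{thm:generic}
There is a smooth irreducible stack $\ZZ$ with affine diagonal which contains the torus $\Gm^3$ as a dense open substack, is not a quotient stack, and does not have the resolution property. In characteristic zero, $\ZZ$ can be chosen to have a projective good moduli space.
\end{thm}

\begin{proof}
For $\XX_{\PP^1}$, the integers $n_1=n_2=1$ satisfy Eq.~\eqref{eq:n}. Hence $E_1\oplus E_2$ extends to a vector bundle $W$ of rank $4$. Let $\ZZ_0$ be the total space of $W\oplus W$.

A point of $\ZZ_0$ over $z\in\Gm$ consists of $E_1$ and $E_2$, with two vectors in each. The locus where these vectors form bases is open and dense. It is isomorphic to
\[ \Gm\times(\GL_2/\SL_2)^2\simeq\Gm^3 . \]

Let $\mathfrak P$ be the bundle of lines in $W\oplus W\oplus\OO$. It contains $\ZZ_0$ as an open substack, and the zero section of $\ZZ_0$ is closed in it. Let $\ZZ$ be any open substack of $\mathfrak P$ containing $\ZZ_0$. It is smooth and irreducible. It is representable and separated over $\XX_{\PP^1}$, so its diagonal is affine. Every vector bundle on $\ZZ$ restricts to one on the closed substack $\XX_{\PP^1}$. Proposition \ref{prop:cycle} and Lemma \ref{lem:no} therefore apply to $\ZZ$ at $x_0$.

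In characteristic zero, consider the graded $\OO_{\PP^1}$-algebra
\[ \mathcal R=\bigoplus_{n\ge0}\pi_*\Sym^n(W\oplus W\oplus\OO)^* . \]
It is finitely generated by Hilbert's theorem, and $\mathcal R_0=\OO_{\PP^1}$. Take for $\ZZ$ the complement of the common zero locus of $\mathcal R_{>0}$ in $\mathfrak P$. It contains $\ZZ_0$, because the last coordinate is a section of $\mathcal R_1$. Over each of the two affine charts of $\PP^1$, we have
\[ \ZZ=[(V\times\PP^8)^{ss}/\SL_2\times\Sp_4] , \]
the semistable locus of geometric invariant theory. Hence $\ZZ\to\Proj\mathcal R$ is a good moduli space, and $\Proj\mathcal R$ is projective over $\PP^1$.
\end{proof}

\subsection{A stack with no new vector bundles}

On $\XX_{\PP^1}$, the factor $\Sp_4$ still acts non-trivially on the bundle $W$ above. Crossing divisors allow us to eliminate every non-trivial action.

\begin{thm}\label{thm:none}
In characteristic zero, there is a smooth stack $\XX$ with affine diagonal and a good moduli space $\pi:\XX\to S$, where $S$ is a smooth projective rational surface, such that
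\begin{enumerate}
\item the stabilizer of every closed point is a semisimple group of positive dimension;
\item every vector bundle on $\XX$ is pulled back from $S$.
\end{enumerate}
\end{thm}

\begin{proof}
Blow up $\PP^1\times\PP^1$ at three points lying in distinct fibers of the first projection. The resulting surface $S$ has three disjoint reducible fibers. Each consists of two smooth curves meeting transversally in one point. Let $I=\{1,2,3\}$. For $\{i,j,l\}=I$, attach the arrows $i\to j$ and $i\to l$ to the two components of the $i$-th fiber. This is a degeneration datum, and (1) follows from Proposition \ref{prop:local}.

Let $W$ be a vector bundle on the associated stack. At the three nodes, Eq.~\eqref{eq:formula} gives
\[ q_1\ge q_2+q_3, \qquad q_2\ge q_3+q_1, \qquad q_3\ge q_1+q_2 . \]
Adding these inequalities, we find $q_1=q_2=q_3=0$. By Proposition \ref{prop:formula}(2), the stabilizer of every closed point acts trivially on the fiber of $W$. According to \cite[Theorem 10.3]{Alper}, a vector bundle with this property descends to the good moduli space.
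\end{proof}

\section{Abelian stabilizers}

In this last section, $k$ has characteristic zero. We show that non-abelian stabilizers cannot be avoided in the projective case of Theorem \ref{thm:generic}. The argument adapts the use of the tangent bundle for effective orbifolds (compare \cite{EHKV, Totaro}).

We need the local structure theorem of \cite[Theorem 4.12]{AHR}. Let $\XX$ have affine diagonal and a good moduli space $\pi:\XX\to X$, and let $x$ be a closed point. The theorem provides an affine $G_x$-scheme $\Spec A$, a fixed point $u$ lying over $x$, and an \'etale map $\Spec A^{G_x}\to X$ such that
\begin{equation}\label{eq:slice}
[\Spec A/G_x]\simeq\XX\times_X\Spec A^{G_x}.
\end{equation}
We also use that $\pi_*$ preserves coherence \cite[Theorem 4.16]{Alper}. By Eq.~\eqref{eq:slice}, it has no higher direct images on quasi-coherent sheaves.

\begin{thm}
Let $\XX$ be a smooth stack with affine diagonal and a good moduli space $\pi:\XX\to X$, where $X$ is projective or affine. Assume that
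\begin{enumerate}
\item the stabilizers are trivial on a dense open substack;
\item the stabilizer of each closed point acts trivially on its Lie algebra, as is the case if it is abelian or finite.
\end{enumerate}
Then $\XX$ is a quotient stack with the resolution property.
\end{thm}

\begin{proof}
\fbox{Step 1} The cotangent complex $\mathbb L$ of $\XX$ is perfect, of amplitude $[0,1]$. Denote its cohomology sheaves by $\HH^0$ and $\HH^1$. By Eq.~\eqref{eq:slice}, its derived fiber at a closed point $x$ is the complex
\[ T_u^*\Spec A\xrightarrow{\ 0\ }\mathfrak g_x^* . \]
In particular, the fiber of $\HH^1$ at $x$ is $\mathfrak g_x^*$, which is a trivial representation by (2). Since $\pi_*$ is exact, the map $\pi^*\pi_*\HH^1\to\HH^1$ is onto at every closed point. Hence it is onto.

For large $m$, we thus have a surjection $F=\pi^*\OO(-m)^{\oplus r}\to\HH^1$. The obstruction to lifting it to a map $F\to\mathbb L[1]$ lies in
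\[ \Ext^2(F,\HH^0)=H^2\big(X,(\pi_*\HH^0)(m)\big)^{\oplus r}, \]
which vanishes for large $m$. Complete a lift to a distinguished triangle
\[ \mathbb L\to W\to F\to\mathbb L[1] . \]
The complex $W$ is perfect of amplitude $[0,1]$, and $\HH^1(W)=0$. So $W$ is a vector bundle. The long exact sequence of derived fibers shows that $W_x$ contains $T_u^*\Spec A$.

\fbox{Step 2} The kernel $K$ of the action of $G_x$ on $T_u^*\Spec A$ is linearly reductive. It therefore acts trivially on the completed local ring at $u$, and hence on the component of the smooth scheme $\Spec A$ through $u$. The \'etale map $[\Spec A/G_x]\to\XX$ preserves stabilizers, by Eq.~\eqref{eq:slice}. So (1) forces $K=1$, and $W_x$ is a faithful representation of $G_x$.

\fbox{Step 3} By linear reductivity, the identity of $W_x$ extends to an equivariant map $W_x\otimes\OO\to W$ over $\Spec A$. The locus where it is not invertible is closed and invariant, and does not contain the closed orbit $\{u\}$. After shrinking $\Spec A^{G_x}$ around the image of $u$, we may assume that this locus is empty.

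Over $\Spec A^{G_x}$, the morphism $\XX\to X\times B\GL_N$ defined by $W$ is then the composition of the affine morphisms
\[ [\Spec A/G_x]\to\Spec A^{G_x}\times BG_x\to\Spec A^{G_x}\times B\GL_N . \]
Here we work on each connected component of $\XX$, so that the rank $N$ of $W$ is constant. These charts cover $X$, and affineness is \'etale local on the target. Lemma \ref{lem:yes} completes the proof.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alper} J.~Alper, \emph{Good moduli spaces for Artin stacks}, Ann. Inst. Fourier \textbf{63} (2013), 2349--2402.

\bibitem{AHR} J.~Alper, J.~Hall and D.~Rydh, \emph{A Luna \'etale slice theorem for algebraic stacks}, Ann. of Math. \textbf{191} (2020), 675--738.

\bibitem{BL} E.~Becerra and E.~Lupercio, \emph{Regular bundles on orbifolds: a short proof of presentability}, arXiv:2609.08125.

\bibitem{EHKV} D.~Edidin, B.~Hassett, A.~Kresch and A.~Vistoli, \emph{Brauer groups and quotient stacks}, Amer. J. Math. \textbf{123} (2001), 761--777.

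\bibitem{Gross} P.~Gross, \emph{Tensor generators on schemes and stacks}, Algebr. Geom. \textbf{4} (2017), 501--522.

\bibitem{JM} B.~Jelenc and J.~Mr\v{c}un, \emph{Homotopy sequence of a topological groupoid with a basegroup and an obstruction to presentability of proper regular Lie groupoids}, arXiv:1206.5763.

\bibitem{JKTY} M.~Joswig, M.~Kummer, A.~Thom and C.~H.~Yun, \emph{Some thoughts and experiments on Bergman's compact amalgamation problem}, arXiv:2304.08365.

\bibitem{Kresch} A.~Kresch, \emph{Flattening stratification and the stack of partial stabilizations of prestable curves}, Bull. Lond. Math. Soc. \textbf{45} (2013), 93--102.

\bibitem{KV} A.~Kresch and A.~Vistoli, \emph{On coverings of Deligne-Mumford stacks and surjectivity of the Brauer map}, Bull. London Math. Soc. \textbf{36} (2004), 188--192.

\bibitem{LSX} C.~Laurent-Gengoux, M.~Sti\'enon and P.~Xu, \emph{Non-abelian differentiable gerbes}, Adv. Math. \textbf{220} (2009), 1357--1427.

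\bibitem{Pardon} J.~Pardon, \emph{Enough vector bundles on orbispaces}, Compos. Math. \textbf{158} (2022), 2046--2081.

\bibitem{Richardson} R.~W.~Richardson, \emph{Affine coset spaces of reductive algebraic groups}, Bull. London Math. Soc. \textbf{9} (1977), 38--41.

\bibitem{SK} M.~Sato and T.~Kimura, \emph{A classification of irreducible prehomogeneous vector spaces and their relative invariants}, Nagoya Math. J. \textbf{65} (1977), 1--155.

\bibitem{Thomason} R.~W.~Thomason, \emph{Equivariant resolution, linearization, and Hilbert's fourteenth problem over arbitrary base schemes}, Adv. Math. \textbf{65} (1987), 16--34.

\bibitem{Totaro} B.~Totaro, \emph{The resolution property for schemes and stacks}, J. Reine Angew. Math. \textbf{577} (2004), 1--22.

\bibitem{Trentinaglia} G.~Trentinaglia, \emph{On the role of effective representations of Lie groupoids}, arXiv:0903.5422.

\end{thebibliography}

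\end{document}
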